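\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Quantum walks on random regular graphs]{Ergodic theorems for quantum walks and Gaussian waves on random regular graphs}
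\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quantum walk $\exp(-\ii tA)\psi$ on a random $d$-regular graph with $N$ vertices, for fixed $d\ge3$. With high probability, for every starting vertex, the time-averaged law of the walk becomes uniform in total variation once the averaging time is large compared with $\log N$, and not before. On these time scales, a general state with energy in the bulk equidistributes exactly when its mean return probability tends to zero. These results come from a proof of the random wave conjecture for such graphs: all nontrivial eigenvectors have asymptotically Gaussian entries of full variance, and orthogonal real eigenvectors are asymptotically independent. The same holds for all bulk quasimodes of width $o(1/\log N)$, and this width is optimal.
\end{abstract}

\maketitle

\section{Introduction}

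The ergodic theorem for Markov chains says that a random walk on a finite connected regular graph spends, in the long run, the same fraction of its time at each vertex. On a random regular graph with $N$ vertices, the law of the walk is close to uniform after a time of order $\log N$, whatever the starting point \cite{LS}.

Now replace the random walk by the quantum walk $\ee^{-\ii tA}\psi$, where $A$ is the adjacency matrix and $\|\psi\|=1$. The fraction of time spent at the vertex $u$ becomes
\[
\mu_{\psi,T}(u)=\frac1T\int_0^T|(\ee^{-\ii tA}\psi)(u)|^2\,\dd t\,,\qquad
\mu_{\psi,\infty}(u)=\lim_{T\to\infty}\mu_{\psi,T}(u)=\sum_\lambda|(P_\lambda\psi)(u)|^2\,,
\]
where the $P_\lambda$ are the eigenprojections of $A$. Nothing forces this limit to be uniform. Boutet de Monvel and Sabri \cite{BdMS} proved that point masses do equidistribute on large discrete tori, when tested against suitable observables, and found the limiting profile on many other crystal lattices. They raised the same question for regular graphs with few cycles, where quantum ergodicity is known but does not give the dynamical statement.

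In this paper we answer the question for random regular graphs of any fixed degree. We obtain convergence in total variation, from all starting vertices at once, on the optimal time scale. Large girth and a spectral gap would not suffice for this, see \S~\ref{sec:det}. The main work is to show that the stationary and almost stationary states of these graphs obey Berry's random wave model \cite{Berry}.

\subsection*{Notation}
Fix $d\ge3$ and put $q=d-1$. Graphs are simple and $d$-regular, with vertex set $V=\{1,\dots,N\}$ and $dN$ even. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $\ell^2(V)$, $\fu$ for the uniform probability on $V$, and $\langle a\rangle=\frac1N\sum_ua(u)$. Also $\|\mu-\fu\|_\TV=\frac12\sum_u|\mu(u)-\frac1N|$ and $\mu_{v,T}=\mu_{\delta_v,T}$.

In Section~\ref{sec:typ} we define a class of \emph{typical} graphs. A uniformly random $d$-regular graph is typical with probability tending to one. All our theorems are deterministic statements about typical graphs with $N$ large, or about arbitrary sequences of them with $N\to\infty$. Positive constants $c,C$ may change from line to line. They depend only on $d$ and on parameters declared to be fixed.

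\subsection{Case of point masses}

\begin{thm}\label{thm:point}
The following hold on typical graphs.
\begin{enumerate}[\rm(1)]
\item For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for $N$ large enough,
\[
\|\mu_{v,T}-\fu\|_\TV\le\varepsilon\qquad\text{for all }v\in V\text{ and all }T\in[C_\varepsilon\log N,\infty]\,.
\]
\item Uniformly in $v$ and $T$, we have $\|\mu_{v,T}-\fu\|_\TV\ge\min(1,c\,T^{-1}\log N)-o(1)$.
\item For all $v$, we have $\|\mu_{v,\infty}-\fu\|_\TV\le N^{-c}$.
\end{enumerate}
\end{thm}

So $\mu_{v,T}$ becomes uniform if and only if $T/\log N\to\infty$. In that regime, the time average $\sum_ua(u)\mu_{v,T}(u)$ approaches the space average $\langle a\rangle$ uniformly over $|a|\le1$. The observable may depend on the graph, on $v$ and on $T$.

\subsection{General initial states}
The mean return probability of $\psi$ is
\[
\cR_T(\psi)=\frac1{T^2}\int_0^T\!\!\int_0^T|\langle\psi,\ee^{-\ii(t-t')A}\psi\rangle|^2\,\dd t\,\dd t'\,,\qquad
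\cR_\infty(\psi)=\sum_\lambda\|P_\lambda\psi\|^4\,.
\]
We say that a sequence of unit vectors $\psi_N$ \emph{has its energy in the bulk} if every weak limit of the spectral measures $\sum_\lambda\|P_\lambda\psi_N\|^2\delta_\lambda$ gives full mass to the open interval $(-2\sqrt q,2\sqrt q)$.

\begin{thm}\label{thm:state}
The following hold on typical graphs.
\begin{enumerate}[\rm(1)]
\item If $\psi=\psi_N$ has its energy in the bulk and $T=T_N\le\infty$ satisfies $T/\log N\to\infty$, then
\[
c\,\cR_T(\psi)-o(1)\le\|\mu_{\psi,T}-\fu\|_\TV\le\sqrt{\cR_T(\psi)/2}+o(1)\,.
\]
\item For every unit vector $\psi$,
\[
\big\langle(N\mu_{\psi,\infty}-1)^2\big\rangle=\sum_{\lambda\ne d}\Big(\|P_\lambda\psi\|^4+|\langle\overline\psi,P_\lambda\psi\rangle|^2\Big)+O(N^{-c})\,.
\]
\end{enumerate}
\end{thm}

\subsection{Eigenvectors and quasimodes}
We view a function $x$ on $V$ as a random variable by evaluating it at a uniform vertex, and normalize it by $\langle x^2\rangle=1$. Eigenvectors then obey Wick's rule.

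\begin{thm}\label{thm:eig}
Fix $k\ge1$. Let $x^1,\dots,x^k$ be any real eigenvectors of a typical graph, not necessarily distinct, with $\langle x^l\rangle=0$ and $\langle(x^l)^2\rangle=1$. Then
\[
\langle x^1\cdots x^k\rangle=\sum_{\mathcal P}\prod_{\{l,l'\}\in\mathcal P}\langle x^lx^{l'}\rangle+O(N^{-c})\,,
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,k\}$ into pairs.
\end{thm}

In particular, the entries of every such eigenvector are asymptotically standard Gaussian. Another consequence is a form of quantum ergodicity with only boundedly many exceptions.

\begin{cor}\label{cor:qe}
Let $(\psi_j)$ be a real orthonormal eigenbasis of a typical graph. For every real $a$ with $\langle a^2\rangle\le1$ and every $\varepsilon\ge N^{-c}$, at most $4\varepsilon^{-2}$ indices $j$ satisfy $|\langle\psi_j,a\psi_j\rangle-\langle a\rangle|>\varepsilon$.
\end{cor}

To reach times close to $\log N$, we need much less accurate solutions of the eigenvalue equation. Call $x:V\to\R$ a \emph{$(\lambda,\beta)$-quasimode} if
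\[
\langle x^2\rangle=1\qquad\text{and}\qquad\langle((A-\lambda)x)^2\rangle\le\beta^2\,.
\]

\begin{thm}\label{thm:quasi}
Fix $m\ge1$ and $\kappa>0$, and let $\beta_N=o(1/\log N)$. On a sequence of typical graphs, let $x^l_N$ be $(\lambda^l_N,\beta_N)$-quasimodes with $|\lambda_N^l|\le2\sqrt q-\kappa$, for $l=1,\dots,m$. Assume that the matrices $(\langle x_N^lx_N^{l'}\rangle)$ converge to $\Gamma$. If $o$ is a uniform vertex, then $(x_N^1(o),\dots,x_N^m(o))$ converges in law to the centered Gaussian vector of covariance $\Gamma$.
\end{thm}

This fails for $\beta_N=\varepsilon/\log N$, however small $\varepsilon>0$ is. See Remark~\ref{rem:sharp}.

\subsection{Earlier results and perspectives}
The study of time-averaged mixing of quantum walks goes back to \cite{AAKV}. The speed of convergence of $\mu_{v,T}$ to $\mu_{v,\infty}$ on Erd\H{o}s--R\'enyi graphs is considered in \cite{CLR}, and discrete-time counterparts of \cite{BdMS} appear in \cite{KS}. On regular expanders with few short cycles, quantum ergodicity \cite{ALM,A} controls most eigenvectors for each given observable, with a rate which is at best logarithmic. On random regular graphs of fixed degree, a local law and nearly optimal sup norm bounds were proved in \cite{BHY} for large $d$ and in \cite{HY} for all $d\ge3$. We use the results of \cite{HY}.

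The Gaussian model for eigenvectors of regular graphs was proposed by Elon \cite{Elon}. For degrees growing polynomially with $N$, Gaussian behavior is proved in \cite{BoHY}. The work closest to ours is that of Backhausz and Szegedy \cite{BS}. They showed that at fixed degree, every almost eigenvector of mean zero is locally close to a Gaussian wave on the tree, of some variance $\sigma^2\in[0,1]$. The missing mass $1-\sigma^2$ sits on $o(N)$ vertices, and their theorem allows $\sigma=0$. He, Huang and Yau \cite{HHY} proved that $\sigma=1$ for the eigenvectors of the extreme eigenvalues. Theorems~\ref{thm:eig} and~\ref{thm:quasi} give $\sigma=1$ for all nontrivial eigenvectors and all bulk quasimodes of width $o(1/\log N)$. By \cite{BS}, their local limits are therefore the Gaussian waves of variance one. We are not aware of an earlier proof of this in the bulk, nor of the independence between different energies. Both facts are needed for the quantum walk.

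Three ideas come from \cite{BS}: comparing the entropy of a star with that of an edge, adding a Gaussian wave to the given function, and differentiating along the heat flow. The underlying count also appears in \cite{Bow}, and the non-backtracking variables we use are familiar from \cite{A}. Our contribution is a finite-volume version of this scheme whose error is \emph{linear in the width of the quasimode at every signal strength} down to a negative power of $N$ (Proposition~\ref{prp:info}). It implies that a bulk quasimode of width $\beta$ has mass $O(\beta)$ in each dyadic range of large values up to $N^c$, apart from a summable error. A separate $\ell^p$ estimate deals with larger values. There are about $\log N$ dyadic ranges, which explains the threshold.

\section{Typical graphs}\label{sec:typ}

Let $\mathcal T$ be the $d$-regular tree. Its spectral measure at a vertex is the Kesten--McKay law $\rho_d$. For $z\notin[-2\sqrt q,2\sqrt q]$, let $\zeta$ be the solution of $z=q\zeta+\zeta^{-1}$ with $|\zeta|<q^{-1/2}$. Then
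\begin{equation}\label{e:green}
(z-A_{\mathcal T})^{-1}(u,v)=\frac{\zeta^{1+\dist(u,v)}}{1-\zeta^2}\,.
\end{equation}

The \emph{star} at a vertex consists of that vertex and its $d$ neighbors. Put $K=\lfloor N^{1/(4d+4)}\rfloor$. Suppose the neighbors $v_1,\dots,v_d$ of each vertex $v$ have been ordered. The \emph{type} $\pi_\sigma$ of a coloring $\sigma:V\to\{1,\dots,K\}$ is the law of $(\sigma(v),\sigma(v_1),\dots,\sigma(v_d))$ for uniform $v$. Given a type $\pi$, let $\bar\pi$ be the average of its $(0,i)$-marginals over $1\le i\le d$. This is the law of the colors on a uniform directed edge. We write $H$ for Shannon entropy and $h$ for differential entropy.

For suitable constants $c_0,C_0>0$, we call a graph \emph{typical} if it has the following properties.
\begin{enumerate}[\rm(T1)]
\item For some ordering of the neighbors, each type $\pi$ is realized by at most
\[
\exp\big(N[H(\pi)-\tfrac d2H(\bar\pi)]+\sqrt N\big)
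\]
colorings.
\item Every set of $k\le N/2$ vertices spans at most $k(1+C_0/\log(N/k))$ edges.
\item All eigenvalues but the top one satisfy $|\lambda|\le2\sqrt q+N^{-c_0}$. Every unit eigenvector satisfies $\|\psi\|_\infty\le(\log N)^{C_0}N^{-1/2}$. The empirical distribution function of the eigenvalues is uniformly within $N^{-c_0}$ of that of $\rho_d$.
\item For all but $N^{1-c_0}$ vertices $o$, the ball of radius $c_0\log N$ about $o$ is a tree, and $(z-A)^{-1}(u,v)$ is within $N^{-c_0}$ of the right side of \eqref{e:green} whenever $u,v$ lie in the star at $o$, $|z|\le2d$ and $\im z\ge N^{-c_0}$.
\end{enumerate}

\begin{lem}
There are $c_0,C_0$ such that a uniformly random $d$-regular graph is typical with probability $1-o(1)$.
\end{lem}

\begin{proof}
Properties (T3) and (T4) are weak forms of the theorems of Huang and Yau \cite{HY} on extreme eigenvalues, delocalization, rigidity and the entries of the Green function.

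For the other two we use the configuration model, a uniform matching of $dN$ half-edges. It produces a simple graph with probability bounded below, and that graph is then uniform \cite{Bol}.

Fix a type $\pi$. There are at most $\ee^{NH(\pi)}$ ways to assign star patterns to the vertices with frequencies $\pi$. Such an assignment labels each half-edge by a pair of colors $(a,b)$, which occurs $n_{ab}=dN\bar\pi(a,b)$ times. It comes from a coloring only if each label $(a,b)$ is matched to a label $(b,a)$. When this is possible, its probability is
\[
\frac{\prod_{a<b}n_{ab}!\prod_a(n_{aa}-1)!!}{(dN-1)!!}\le\Big(dN\,\frac{\prod_{a,b}n_{ab}!}{(dN)!}\Big)^{1/2}\le\ee^{-\frac d2NH(\bar\pi)+CK^2\log N}\,.
\]
There are at most $(N+1)^{K^{d+1}}=\ee^{o(\sqrt N)}$ types. Markov's inequality and a union bound give (T1).

The expected number of $k$-sets spanning at least $j$ edges, where $k\le N/2$ and $2j\le dk$, is at most
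\[
\binom Nk\binom{dk}{2j}(2j-1)!!\,N^{-j}\le C^k(k/N)^{j-k}\,.
\]
Take the least integer $j$ with $j-k>C_0k/\log(N/k)$. Since $j-k\ge1$, the bound is at most $(k/N)^{1/2}(C\ee^{-C_0/2})^k$. For large $C_0$, its sum over $k$ tends to zero. This gives (T2).
\end{proof}

\section{An information inequality}\label{sec:info}

We observe a quasimode on a random star, through Gaussian noise. We will show that, to estimate its non-backtracking amplitude on one edge, the whole star is hardly more useful than that edge alone.

\subsection{The noise}\label{sec:noise}
Let $0<\beta\le1$ and $|\lambda|\le2\sqrt q+\beta$. Choose $\theta\in[\beta,\pi-\beta]$ minimizing $|\lambda-2\sqrt q\cos\theta|$, and set
\[
\zeta=\frac{\ee^{-\ii\theta}}{\sqrt{q+\beta}}\,,\qquad z=q\zeta+\zeta^{-1}\,.
\]
Then $|z-\lambda|\le C\beta$ and $\im z=\beta\sin\theta/\sqrt{q+\beta}\ge c\beta^2$.

We write a function on a star as $y=(y_0,\dots,y_d)\in\R^{d+1}$, with $y_0$ the value at the center, and put $y_e=(y_0,y_1)$. Consider the complex linear forms
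\[
f_0(y)=zy_0-\sum_{i=1}^dy_i\,,\qquad f_i(y)=y_i-\zeta y_0\,,\qquad g_i(y)=y_0-\zeta y_i\qquad(1\le i\le d)\,.
\]
They satisfy
\begin{equation}\label{e:nb}
g_i=\zeta\Big(f_0+\sum_{j\ne0,i}f_j\Big)\,,\qquad(1-\zeta^2)y_0=g_i(y)+\zeta f_i(y)\,.
\end{equation}
Define two Euclidean norms by
\[
|y|_\star^2=\beta^{-1}|f_0(y)|^2+\sum_{i=1}^d|f_i(y)|^2\,,\qquad|y_e|_e^2=|f_1(y)|^2+|g_1(y)|^2\,.
\]
By \eqref{e:nb} and symmetry, $|y_e|_e\asymp|y_0|+|y_1|$. Cauchy--Schwarz gives $|g_i|^2\le\beta^{-1}|f_0|^2+q^{-1}|\sum_{j\ne0,i}f_j|^2$. Since $f_j-f_k=y_j-y_k$ for $j,k\ge1$, it follows that
\begin{equation}\label{e:gap}
|y|_\star^2-|(y_0,y_i)|_e^2\ge\frac1q\sum_{\substack{j<k\\ j,k\ne0,i}}(y_j-y_k)^2\,.
\end{equation}

Let $Z$ be the restriction to a star of the centered real Gaussian field on $\mathcal T$ with covariance $\beta|z-A_{\mathcal T}|^{-2}$.

\begin{lem}\label{lem:noise}
The variables $\beta^{-1/2}f_0(Z),f_1(Z),\dots,f_d(Z)$ are orthonormal in complex $L^2$, and so are $f_1(Z),g_1(Z)$. The vectors $Z$ and $Z_e$ are standard Gaussian for the norms $|\cdot|_\star$ and $|\cdot|_e$, and
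\begin{equation}\label{e:bethe}
h(Z)-\frac d2h(Z_e)=\frac12\log(2\pi\ee\beta)-\int\log|z-t|\,\dd\rho_d(t)\,.
\end{equation}
\end{lem}

\begin{proof}
Let $R=(z-A_{\mathcal T})^{-1}$, so the covariance is $\beta R^*R$. By \eqref{e:green}, $R(\delta_i-\zeta\delta_0)$ equals $\zeta^{1+\dist(i,\cdot)}$ on the branch of $\mathcal T\setminus\{0\}$ containing $i$, and vanishes elsewhere. Its squared norm is $\sum_{k\ge0}q^k|\zeta|^{2k+2}=\beta^{-1}$. Similarly, $R(\delta_0-\zeta\delta_1)$ lives on the complement of the branch of $1$. Finally $R(z\delta_0-\sum_i\delta_i)=\delta_0$. Disjointness of supports gives the orthonormality.

If $M$ is the square matrix of either family of forms and $\Sigma$ is the corresponding covariance, then $M\Sigma M^*=I$, so $\Sigma^{-1}=M^*M$. This identifies the norms. The values of $|\det M|$ are $\beta^{-1/2}|z-d\zeta|=\beta^{-1/2}|1-\zeta^2|/|\zeta|$ and $|1-\zeta^2|$. Hence \eqref{e:bethe} amounts to
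\[
\int\log|z-t|\,\dd\rho_d(t)=-\log|\zeta|-\big(\tfrac d2-1\big)\log|1-\zeta^2|\,.
\]
On the upper half-plane, both sides are real parts of holomorphic functions of $z$ with derivative $\zeta/(1-\zeta^2)$, and their difference vanishes at infinity.
\end{proof}

\subsection{Stars and edges}
Let $x^l$ be a $(\lambda_l,\beta)$-quasimode with $|\lambda_l|\le2\sqrt q+\beta$, for $l=1,\dots,m$, and write $x=(x^1,\dots,x^m)$. Let $o$ be a uniform vertex and $o_1,\dots,o_d$ its neighbors in uniformly random order. Put
\[
X=(x(o),x(o_1),\dots,x(o_d))\in(\R^m)^{d+1}\,.
\]
Each component $l$ has its own $z_l,\zeta_l,f_i^l,g_i^l$ and noise $Z^l$, as in \S~\ref{sec:noise}. We take these noises independent of each other and of $X$, write $Z=(Z^l)_l$, and add the squared norms over $l$. For $s>0$, set
\[
Y=\sqrt s\,X+Z\,,\qquad F=(f_1^l(X))_{l\le m}\,,\qquad D(s)=\E\,\big|\E[F\mid Y]-\E[F\mid Y_e]\big|^2\,.
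\]
The law of $(X,Z)$ is invariant under permutations of the $d$ neighbors, and that of $(X_e,Z_e)$ under reversal of the edge. Note also that
\begin{equation}\label{e:resid}
\E|f_0^l(X)|^2=\langle|(z_l-A)x^l|^2\rangle\le C\beta^2\,,\qquad\E|X|_\star^2\le C\,.
\end{equation}

\begin{prp}\label{prp:info}
Fix $m$. There is $c_1\in(0,c_0/3]$ such that on a typical graph, for all $\beta,S\in[N^{-c_1},1]$ and all quasimodes as above,
\[
\int_0^SD(s)\,\dd s\le C\beta S\,.
\]
\end{prp}

We use two facts about Gaussian noise. First, let $X$ be square integrable and $Z$ an independent standard Gaussian vector in a Euclidean space. Then the mutual information between $X$ and $\sqrt SX+Z$ is given by \cite{GSV}
\begin{equation}\label{e:immse}
h(\sqrt SX+Z)-h(Z)=\frac12\int_0^S\E\big|X-\E[X\mid\sqrt sX+Z]\big|^2\,\dd s\,.
\end{equation}

The second fact is in the spirit of \cite{PW}. Let $U\in\R^n$ be square integrable, with a law which is a convolution with $\mathcal N(0,vI)$. If $U'$ has a density and $\E|U'-U|^2\le v\varepsilon^2$, then
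\begin{equation}\label{e:cont}
h(U')\le h(U)+\sqrt n\,\varepsilon+\varepsilon^2/2\,.
\end{equation}
Indeed, the density $p$ of $U$ satisfies $-\nabla^2\log p\le v^{-1}I$ and $\E|\nabla\log p(U)|^2\le n/v$. So \eqref{e:cont} follows from $h(U')\le-\E\log p(U')$ and Taylor's formula at $U$.

\begin{proof}[Proof of Proposition~\ref{prp:info}]
Assume $\beta\ge N^{-c_0/3}$, and call a quantity \emph{negligible} if it is $O(\beta^{-C}N^{-c})$. Let $W=(W^l)_l$ consist of independent centered Gaussian fields on $V$, with covariances
\[
\Sigma_l=\beta|z_l-A|^{-2}=-\frac{\beta}{\im z_l}\im(z_l-A)^{-1}\,,\qquad c\beta\le\Sigma_l\le C\beta^{-3}\,.
\]
Put $U=\sqrt S\,x+W$. Let $U_\star$ and $U_e$ be its restrictions to $(o,o_1,\dots,o_d)$ and $(o,o_1)$, where the star is independent of $W$.

Set $\delta=K^{-1/(3m)}$ and let $[y]$ denote the cube of the grid of mesh $\delta$ containing $y$. Color $v$ by $[U(v)]$ if this cube meets the ball of radius $1/\delta$ about the origin of $\R^m$, and by one extra color otherwise. This defines a random coloring $\sigma$ with at most $K$ colors. Let $\sigma_\star,\sigma_e$ be its restrictions to the random star and edge.

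\textbf{Counting.} Conditioning on the type and using (T1), we get
\[
H(\sigma)\le N\,\E\big[H(\pi_\sigma)-\tfrac d2H(\bar\pi_\sigma)\big]+2\sqrt N\,.
\]
By concavity, $\E H(\pi_\sigma)\le H(\sigma_\star)$.

For the edge term we need concentration. The maximal correlation between functions of two jointly Gaussian vectors is attained by linear functions \cite{KR}. So two events depending on the restrictions of $W$ to edges $e$ and $e'$ have covariance at most $C\beta^{-1}\max|\Sigma_l(u,v)|$, the maximum being over $l$, $u\in e$ and $v\in e'$. Now
\[
N^{-2}\sum_{u,v}|\Sigma_l(u,v)|\le N^{-1}\|\Sigma_l\|_{\mathrm{HS}}\le C\beta^{-3}N^{-1/2}\,.
\]
Thus each of the $K^2\le N^{1/8}$ entries of $\bar\pi_\sigma$ has variance at most $C\beta^{-4}N^{-1/2}$. The mean of $\bar\pi_\sigma$ is the law of $\sigma_e$, and $t\log t$ is H\"older of order $3/4$ on $[0,1]$. Hence $|\E H(\bar\pi_\sigma)-H(\sigma_e)|\le C\beta^{-3/2}N^{-1/16}$, and
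\begin{equation}\label{e:disc}
N^{-1}H(\sigma)\le H(\sigma_\star)-\tfrac d2H(\sigma_e)+\text{negligible}\,.
\end{equation}

\textbf{Removing the grid.} The probability $p$ that $o$ receives the extra color is at most $C\beta^{-3}\delta^2$. A $\Z^m$-valued variable with second moment $M$ has entropy at most $C\log(2+M)$. Hence $H([U(o)]\mid\sigma(o))\le Cp\log(N/p)$, which is negligible. By subadditivity, and since conditioning reduces entropy, $N^{-1}H([U]\mid\sigma)$ and $H([U_e]\mid\sigma_e)$ are negligible too. Also $H(\sigma_\star)\le H([U_\star])$. So \eqref{e:disc} remains true with $[U],[U_\star],[U_e]$ in place of $\sigma,\sigma_\star,\sigma_e$.

For a random vector $B\in\R^n$ with a density, let $B'$ be uniform in the cube $[B]$. Then $H([B])+n\log\delta=h(B')\ge h(B)$. We apply this three times. The terms in $\log\delta$ cancel, because $m=m(d+1)-\frac d2\cdot2m$. As $h(U)=h(W)$, we obtain
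\begin{equation}\label{e:diff}
N^{-1}h(W)\le h(U_\star')-\tfrac d2h(U_e)+\text{negligible}\,.
\end{equation}

\textbf{Passing to the tree.} Take $s=S$ in the definition of $Y$. By (T4), the covariance of $W$ on a star differs from that of $Z$ by a negligible amount, on average over the star. We couple the two noises by applying the square roots of their covariances to one standard Gaussian vector, independent of the star. Since $\|\Sigma^{1/2}-\Sigma'^{1/2}\|^2\le\|\Sigma-\Sigma'\|$, the quantities $\E|U_\star'-Y|^2$ and $\E|U_e-Y_e|^2$ are negligible. The laws of $Y$ and $U_e$ are convolutions with $\mathcal N(0,c\beta I)$. So \eqref{e:cont} gives $h(U_\star')\le h(Y)$ and $h(Y_e)\le h(U_e)$, up to negligible errors.

Next, $N^{-1}h(W^l)=\frac12\log(2\pi\ee\beta)-N^{-1}\log|\det(z_l-A)|$. By (T3), an integration by parts and \eqref{e:bethe}, $N^{-1}h(W)$ differs negligibly from $h(Z)-\frac d2h(Z_e)$. If $c_1$ is small enough and $\beta\ge N^{-c_1}$, then \eqref{e:diff} becomes
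\begin{equation}\label{e:mutual}
\big[h(Y)-h(Z)\big]-\tfrac d2\big[h(Y_e)-h(Z_e)\big]\ge-N^{-2c_1}\,.
\end{equation}

\textbf{Conclusion.} For each $s$, the two symmetries and \eqref{e:resid} give
\begin{align*}
\E\big|X-\E[X\mid Y]\big|_\star^2&\le d\,\E\big|F-\E[F\mid Y]\big|^2+C\beta\,,\\
\E\big|X_e-\E[X_e\mid Y_e]\big|_e^2&=2\,\E\big|F-\E[F\mid Y_e]\big|^2=2\,\E\big|F-\E[F\mid Y]\big|^2+2D(s)\,.
\end{align*}
By Lemma~\ref{lem:noise} and \eqref{e:immse}, the left side of \eqref{e:mutual} is at most $C\beta S-\frac d2\int_0^SD(s)\,\dd s$. Since $N^{-2c_1}\le\beta S$, the proof is complete.
\end{proof}

\section{Case of eigenvectors}

\begin{proof}[Proof of Theorem~\ref{thm:eig}]
By the formula expressing moments in terms of cumulants, it suffices to show that the joint cumulant of $x^1(o),\dots,x^k(o)$ is $O(N^{-c})$ for each $k\ge3$. We use Section~\ref{sec:info} with $m=k$ and $\beta=N^{-c_1}$. By (T3), $|\lambda_l|\le2\sqrt q+\beta$ and $|x^l|\le L:=(\log N)^{C_0}$. Proposition~\ref{prp:info} with $S=\beta^{1/k}$ provides $s\in[S/2,S]$ such that $D(s)\le C\beta$. Put $\varepsilon=L^k\beta^{1/(2k)}$.

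Cumulants of linear forms will mean cumulants of their values at $X$. For $J\subset[k]=\{1,\dots,k\}$, set $\zeta_J=\prod_{l\in J}\zeta_l$ and
\[
\cK(J)=\cum\big((f_1^l)_{l\in J},(g_1^l)_{l\notin J}\big)\,.
\]
Reversing the edge shows that $\cK(J)=\cK(J^c)$.

\textbf{A linear relation.} Let $i_1,\dots,i_k\in\{1,\dots,d\}$, and let $J$ be any nonempty level set of $l\mapsto i_l$. We claim that
\begin{equation}\label{e:rel}
\cum(f^1_{i_1},\dots,f^k_{i_k})=\overline{\zeta_{J^c}}\,\cK(J)+O(\varepsilon)\,.
\end{equation}
By symmetry and relabeling, assume that $J=\{l:i_l=1\}$ and $1\in J$. Write $\xi_l=f_{i_l}^l$, and define the form $\xi_l'$ by $\xi_l'(Z)=\E[\xi_l(Z)\mid Z_e]$. By Lemma~\ref{lem:noise} and \eqref{e:nb}, $\xi_l'=f_1^l$ for $l\in J$ and $\xi_l'=\overline{\zeta_l}\,g_1^l$ for $l\notin J$.

Let $\partial_l$ be the derivative along the complex vector $\E[\xi_l(Z)Z]$. The law of $X$ given $Y=y$ is its unconditional law tilted by $\exp(\sqrt s\,(y,X)_\star-\frac s2|X|_\star^2)$, and similarly for conditioning on $Y_e$. We have $\partial_l(y,X)_\star=\xi_l(X)$ and $\partial_l(y_e,X_e)_e=\xi_l'(X)$. So the function
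\[
\Delta(y)=\E[\xi_1(X)\mid Y=y]-\E[\xi_1(X)\mid Y_e=y_e]
\]
satisfies
\[
\partial_2\cdots\partial_k\Delta(y)=s^{(k-1)/2}\big[\cum(\xi_1,\dots,\xi_k\mid Y=y)-\cum(\xi_1',\dots,\xi_k'\mid Y_e=y_e)\big]\,.
\]
The $\xi_l(Z)$ are independent with unit second moment. Gaussian integration by parts gives
\[
|\E\,\partial_2\cdots\partial_k\Delta(Y)|=|\E[\Delta(Y)\xi_2(Z)\cdots\xi_k(Z)]|\le D(s)^{1/2}\,.
\]
The expectations of the two conditional cumulants thus differ by $O(s^{-(k-1)/2}\beta^{1/2})=O(\varepsilon)$.

By \eqref{e:resid} and \eqref{e:immse}, the mutual information between $X$ and $Y$ is $O(s)$. By Pinsker's inequality, both conditional laws of $X$ are on average within $O(\sqrt s)$ of its unconditional law in total variation. As the variables are bounded by $CL$, dropping the conditioning costs $O(L^k\sqrt s)=O(\varepsilon)$. This proves \eqref{e:rel}.

\textbf{Solving the relations.} Let $J\ne\emptyset,[k]$. Applying \eqref{e:rel} twice to an assignment with level sets $J$ and $J^c$, we get
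\[
\big(\overline{\zeta_{J^c}}-\overline{\zeta_J}\big)\cK(J)=O(\varepsilon)\,.
\]
All $\zeta_l$ have modulus $(q+\beta)^{-1/2}$, so $\cK(J)=O(\varepsilon)$ if $|J|\ne k/2$. This covers singletons, since $k\ge3$. If $|J|=k/2$, split $J^c$ into a singleton and a nonempty remainder. As $d\ge3$, there is an assignment with these three level sets. Comparing $J$ with the singleton in \eqref{e:rel} gives $\cK(J)=O(\varepsilon)$ again.

Hence the left side of \eqref{e:rel} is $O(\varepsilon)$ unless all $i_l$ are equal. Now expand $\cK(\emptyset)$ by \eqref{e:nb}, using $|f_0^l(X)|\le C\beta L$. This yields
\[
\cK([k])=\cK(\emptyset)=q\,\zeta_{[k]}\,\cK([k])+O(\varepsilon)\,.
\]
Since $q|\zeta_{[k]}|\le q^{1-k/2}<1$, we conclude that $\cK(J)=O(\varepsilon)$ for every $J$. The second identity in \eqref{e:nb} then gives $\cum(x^1(o),\dots,x^k(o))=O(\varepsilon)=O(N^{-c})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qe}]
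Put $w_j=N\psi_j^2-1$, so that $\langle\psi_j,a\psi_j\rangle-\langle a\rangle=\langle aw_j\rangle$. The constant eigenvector has $w_j=0$. For the others, Theorem~\ref{thm:eig} gives $\langle w_iw_j\rangle=2\delta_{ij}+O(N^{-c})$. If there are $n$ exceptional indices, we sum their $w_j$ with suitable signs and apply Cauchy--Schwarz to get $n^2\varepsilon^2\le2n+Cn^2N^{-c}$. So $n\le4\varepsilon^{-2}$ as soon as $\varepsilon^2\ge2CN^{-c}$.
\end{proof}

\section{Case of quasimodes}

Quasimodes need not satisfy a sup norm bound such as (T3). We replace it by the following tail estimate. Throughout this section $\kappa>0$ is fixed and $|\lambda|\le2\sqrt q-\kappa$, so that $|\im\zeta|\ge c$.

\begin{prp}\label{prp:tail}
On a typical graph, every $(\lambda,\beta)$-quasimode $x$ satisfies, for all $L\ge1$,
\[
\langle x^2\one_{|x|\ge L}\rangle\le C\big(\beta\log N+L^{-c}+N^{-c}\big)\,.
\]
\end{prp}

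In the proof we take $m=1$ in Section~\ref{sec:info} and put $a=c_1/8$. We may assume that $L$ is large and that $N^{-c_1}\le\beta\le1/\log N$.

\subsection{Moderately large values}
A rare value becomes visible through Gaussian noise at a sharp threshold, as is well known in sparse estimation \cite{DJHS}. The star usually crosses this threshold before the edge does, and this makes $D(s)$ large. Put $\tau=\tau(s)=(2s^{-1}\log s^{-1})^{1/2}$.

\begin{lem}\label{lem:detect}
Fix $n$, $M$ and $0<\delta\le\frac1{10}$. Let $X\in\R^n$ satisfy $\E|X|^2\le M$, let $Z$ be an independent standard Gaussian vector, and let $\widehat X=\E[X\mid\sqrt sX+Z]$. For $s\le s_0(n,M,\delta)$ there is $B\subset\R^n$ with $\PP(X\in B)\le Cs^{1+\delta^4}$ such that, on the event $|Z|\le\delta^2\sqrt s\,\tau$:
\begin{enumerate}[\rm(1)]
\item if $|X|\le(1-3\delta)\tau$, then $|\widehat X|\le2\delta\tau$;
\item if $(1+3\delta)\tau\le|X|\le2\tau$ and $X\notin B$, then $|\widehat X-X|\le3\delta\tau$.
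\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu$ be the law of $X/\tau$, and let $w=X/\tau+Z/(\sqrt s\,\tau)$. The conditional law of $X/\tau$ is proportional to $s^{|w-u|^2}\nu(\dd u)$. For small $s$ we have $\int|u|^2\,\dd\nu\le s$.

In case (1), $|w|\le1-2\delta$. The ball $|u|\le\delta$ contributes at least $\frac12s^{(1-\delta)^2}$ to the normalizing constant, while $\int_{|u|>\delta}|u|\,\dd\nu\le s/\delta$. So $|\widehat X|/\tau\le\delta+2\delta^{-1}s^{1-(1-\delta)^2}\le2\delta$.

For (2), partition the ball $|u|\le2$ into boundedly many cells of diameter at most $\delta^2$. Let $B/\tau$ be the union of the cells of $\nu$-mass less than $s^{1+\delta^4}$. The cell of $X/\tau$ then contributes at least $s^{1+5\delta^4}$ to the normalizing constant. Since $|w|\ge1+2\delta$ and $rs^{r^2}$ decreases for $r\ge\delta$, splitting at $|u|=\delta$ gives
\[
\int_{|u-w|>\delta}|u-w|\,s^{|u-w|^2}\,\nu(\dd u)\le2s^{(1+\delta)^2}+\delta^{-1}s^{1+\delta^2}=o(s^{1+5\delta^4})\,.
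\]
Hence $|\widehat X/\tau-w|\le2\delta$, which implies (2).
\end{proof}

\begin{lem}\label{lem:three}
There is $b\in(0,1)$ such that, if $\beta\le b$, every nonzero $y\in\R^{d+1}$ satisfies at least one of the following:
\begin{enumerate}[\rm(i)]
\item $\beta^{-1/2}|f_0(y)|\ge b|y|_\star$;
\item for some $i\ge1$, $|f_i(y)|\ge b|y|_\star$ and $|(y_0,y_i)|_e\le(1-b)|y|_\star$;
\item $|y_i|<|y_0|$ for all $i\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise take counterexamples with $b\to0$ and $|y|_\star=1$. They are bounded by \eqref{e:gap}, so we may pass to a limit in $y,\lambda,\zeta$. In the limit $\zeta\notin\R$, $\sum_{i\ge1}|f_i(y)|^2=1$ and $\sum_{i\ge1}y_i=\lambda y_0$. By \eqref{e:gap}, for each $i\ge1$, either $f_i(y)=0$ or the $y_j$ with $j\ne0,i$ are all equal.

Suppose $f_i(y)=0$ for some $i\ge1$. Then $y_0=y_i=0$. Some $y_j$ is nonzero, so $f_j(y)\ne0$, and all other neighbor values equal $y_i=0$. This contradicts $\sum_{k\ge1}y_k=\lambda y_0$. So no $f_i(y)$ with $i\ge1$ vanishes. As $d\ge3$, all neighbor values equal $\lambda y_0/d$, and $y_0\ne0$. Since $|\lambda|<d$, (iii) holds in the limit and hence eventually along the sequence, a contradiction.
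\end{proof}

\begin{lem}\label{lem:mid}
We have $\langle x^2\one_{L\le|x|\le N^{2a}}\rangle\le C(\beta\log N+L^{-c}+N^{-c})$.
\end{lem}

\begin{proof}
We may assume $L\le N^{2a}$. Let $\delta=b/10$. Let $\mathcal E_s$ be the event that $X$ satisfies (ii) with $i=1$ and that $1+3\delta\le|X|_\star/\tau\le1+4\delta$. On this event, $|F|\ge10\delta\tau$ and $|X_e|_e\le(1-6\delta)\tau$.

We apply Lemma~\ref{lem:detect} to the star and to the edge, each with its own norm. For small $s$, the event $|Z|_\star\le\delta^2\sqrt s\,\tau$ has probability at least $\frac12$. It is independent of $X$ and implies the same bound on $|Z_e|_e$. On its intersection with $\mathcal E_s\cap\{X\notin B\}$, we get $|\E[F\mid Y]|\ge7\delta\tau$ and $|\E[F\mid Y_e]|\le2\delta\tau$. Therefore $D(s)\ge c\tau^2(\PP(\mathcal E_s)-Cs^{1+\delta^4})$, so that
\[
\E\big[|X|_\star^2\one_{\mathcal E_s}\big]\le CD(s)+Cs^{\delta^4}\log s^{-1}\,.
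\]

Integrate this against $\dd s/s$ over $[N^{-c_1},1/L]$. By Proposition~\ref{prp:info}, each dyadic interval contributes $O(\beta)$ to the integral of $D$. On the other hand, $|\dd\log\tau/\dd\log s|\le1$ and $\tau(N^{-c_1})\ge N^{4a}$. So if $2\tau(1/L)\le|X|_\star\le N^{4a}$, the values of $s$ in our range with $1+3\delta\le|X|_\star/\tau\le1+4\delta$ have measure at least $c$. Using the symmetry between neighbors, we find
\begin{equation}\label{e:good}
\E\big[|X|_\star^2\,;\ X\text{ satisfies (ii)},\ 2\tau(1/L)\le|X|_\star\le N^{4a}\big]\le C(\beta\log N+L^{-c})\,.
\end{equation}

Now let $L\le|x(v)|\le N^{2a}$ and let $u$ be a neighbor of $v$. The stars at $u$ and $v$ cannot both satisfy (iii). Charge $x(v)^2$ to one which does not. That star contains $v$, so its norm is at least $c|x(v)|\ge2\tau(1/L)$. Each star is charged at most $d+1$ times. The stars satisfying (i) contribute $O(\beta)$ to the average, by \eqref{e:resid}. Those of norm greater than $N^{4a}$ form a proportion $O(N^{-8a})$ and contribute $O(N^{-4a})$. The remaining ones are covered by \eqref{e:good}.
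\end{proof}

\subsection{Very large values}
Values larger than a power of $N$ occupy a set which is almost a forest. Such a set carries no good quasimode.

\begin{lem}\label{lem:sparse}
If $y:V\to\R$ is supported on at most $N^{1-a}$ vertices, then
\[
\|y\|\le C\log N\,\|(A-\lambda)y\|\,.
\]
\end{lem}

\begin{proof}
Consider the subgraph induced by the support of $y$ and its neighbors. By (T2), any $j$ of its edges touch at least $j/(1+\varepsilon)$ vertices, with $\varepsilon=C/\log N$. By the weighted form of Hall's theorem, there are weights $\omega(u,v)\ge0$ on its directed edges with
\[
\omega(u,v)+\omega(v,u)=1\,,\qquad\sum_{u\sim v}\omega(u,v)\le1+\varepsilon\,.
\]
Set $\omega=0$ on all other edges. For $(v,w)$ in the subgraph, it follows that
\begin{equation}\label{e:orient}
\sum_{u\sim v,\ u\ne w}\omega(u,v)\le\omega(v,w)+\varepsilon\,.
\end{equation}

Write $\lambda=2\sqrt q\cos\theta$, $\zeta_0=q^{-1/2}\ee^{-\ii\theta}$ and $r=(\lambda-A)y$. The function $f(u,v)=y(v)-\zeta_0y(u)$ vanishes off the subgraph, and as in \eqref{e:nb},
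\[
f(u,v)=\zeta_0\sum_{w\sim v,\ w\ne u}f(v,w)+\zeta_0r(v)\,.
\]
For $1\le p\le2$, put $\|f\|_\omega^p=\sum\omega(u,v)|f(u,v)|^p$. Since $|f(u,v)|\asymp|y(u)|+|y(v)|$, we have $\sum|f|^p\le C\|f\|_\omega^p$ and $\|y\|\le\|y\|_p\le C\|f\|_\omega$. H\"older's inequality gives $|\zeta_0\sum_{w\ne u}f(v,w)|^p\le q^{p/2-1}\sum_{w\ne u}|f(v,w)|^p$. Together with \eqref{e:orient}, this yields
\[
\|f\|_\omega\le q^{1/2-1/p}(1+C\varepsilon)\|f\|_\omega+2\|r\|_p\,.
\]
Take $\frac1p=\frac12+\frac M{\log N}$, with $M$ a constant so large that the first coefficient is at most $1-1/\log N$. As $\|r\|_p\le\ee^M\|r\|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:tail}]
Let $\chi(t)$ be $0$ for $t\le N^{a/2}$, $1$ for $t\ge N^a$, and affine in $\log t$ in between. Then $y=\chi(|x|)x$ is supported on at most $N^{1-a}$ vertices. Let $x^*(v)$ be the maximum of $|x|$ on the star at $v$. For $u$ in this star, the inequality $t\log(t'/t)\le t'$ gives
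\[
|y(u)-\chi(x^*(v))x(u)|\le\frac C{\log N}\min(x^*(v),N^a)\,\one_{x^*(v)\ge N^{a/2}}\,.
\]
Comparing $(A-\lambda)y$ with $\chi(x^*)(A-\lambda)x$, we get
\[
\langle((A-\lambda)y)^2\rangle\le2\beta^2+\frac C{\log^2N}\big\langle\min(|x|,N^a)^2\one_{|x|\ge N^{a/2}}\big\rangle\,.
\]
The last average is at most $\langle x^2\one_{N^{a/2}\le|x|\le N^{2a}}\rangle+N^{-2a}$. Lemmas~\ref{lem:mid} and~\ref{lem:sparse} now give
\[
\langle x^2\one_{|x|\ge N^a}\rangle\le\langle y^2\rangle\le C(\beta\log N+N^{-c})\,.
\]
Adding the estimate of Lemma~\ref{lem:mid} completes the proof.
\end{proof}

\subsection{The Gaussian limit}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
We use Section~\ref{sec:info} with $\beta=\max(\beta_N,N^{-c_1})$. There are $s_N\in[\frac12,1]$ with $D(s_N)\to0$. From any subsequence, extract a further one along which $s_N$, the $\lambda_N^l$ and the law of $(X,Z)$ converge. We keep the same letters for the limits. By Proposition~\ref{prp:tail}, second moments converge. Also $(d-\lambda_N^l)\langle x_N^l\rangle\to0$. So $X_0$ is centered with covariance $\Gamma$, and it remains to show that it is Gaussian.

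Let $\Lambda$ be the diagonal matrix of the limiting energies. Both $X$ and $Z$ take values in
\[
\mathcal H=\{y\in(\R^m)^{d+1}:y_1+\dots+y_d=\Lambda y_0\}\,.
\]
By Lemma~\ref{lem:noise}, the covariance of each $Z^l$ has rank at least $d$. So $Z$, and hence $Y$, has a positive density on $\mathcal H$. The covariance of $Z_e$ is nondegenerate. By Bayes' formula, the functions $y_e\mapsto\E[F\mid Y_e=y_e]$ therefore converge locally uniformly to the corresponding function for the limit, which is smooth. For bounded continuous $\varphi$, we have before the limit
\[
\big|\E\big[(F-\E[F\mid Y_e])\varphi(Y)\big]\big|\le\|\varphi\|_\infty D(s_N)^{1/2}\,.
\]
The integrands are bounded in $L^2$, so we may pass to the limit. We obtain $\E[F\mid Y]=\E[F\mid Y_e]$. Since no $\zeta_l$ is real, taking real and imaginary parts gives
\[
\E[X_0\mid Y]=\Phi(Y_0,Y_1)\,,\qquad\E[X_1\mid Y]=\Phi(Y_1,Y_0)\,,
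\]
where $\Phi(y_e)=\E[X_0\mid Y_e=y_e]$ and we used reversal of the edge.

By symmetry between neighbors, $\Phi(y_0,y_1)=\Phi(y_0,y_2)$ on $\mathcal H$. As $d\ge3$, the triple $(y_0,y_1,y_2)$ is arbitrary, so $\Phi$ depends on its first variable only. Thus $\E[X_i\mid Y]=\Phi(Y_i)$ for $0\le i\le d$. Since $X\in\mathcal H$, we get
\[
\Phi(y_1)+\dots+\Phi(y_d)=\Lambda\Phi(y_0)\qquad\text{on }\mathcal H\,.
\]
Differentiating along $(y_1,y_2)\mapsto(y_1+t,y_2-t)$ shows that $\Phi'(y_1)=\Phi'(y_2)$ for all $y_1,y_2$. So $\Phi$ is affine.

Finally, let $p$ be the density of $Y_0$ and $\Sigma_0$ the covariance of $Z_0$. As $\Phi(Y_0)=\E[X_0\mid Y_0]$, differentiating the convolution defining $p$ gives $\sqrt s\,\Phi(y)=y+\Sigma_0\nabla\log p(y)$. Hence $\log p$ is quadratic and $Y_0$ is Gaussian. Dividing its characteristic function by that of $Z_0$, we see that $X_0$ is Gaussian.
\end{proof}

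\begin{rem}\label{rem:sharp}
The width cannot be improved. Let $x$ be a normalized eigenvector with eigenvalue $\lambda$ in the bulk. Take a ball of radius $R+1$ which is a tree of size $o(N)$, with $R\asymp\log N$. The radial eigenfunction of $\mathcal T$ at energy $\lambda$ has mass of order one on each pair of consecutive spheres. Multiply it by $(1-r/R)_+$, where $r$ is the distance to the center, and normalize. This gives a $(\lambda,C/R)$-quasimode $x'$ supported on $o(N)$ vertices, and $\langle xx'\rangle\to0$ by Proposition~\ref{prp:tail}. After normalization, $x+\varepsilon x'$ has width $O(\varepsilon/\log N)$, but its limiting variance is $(1+\varepsilon^2)^{-1}$.
\end{rem}

\section{Quantum dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:state}]
Let $\rho$ be the average over $t\in[0,T]$ of the orthogonal projection onto $\ee^{-\ii tA}\psi$, or the limit of this average if $T=\infty$. Then $\mu_{\psi,T}(u)=\rho(u,u)$ and $\cR_T(\psi)=\tr\rho^2$. In trace norm, $\|\ee^{-\ii tA}\rho\,\ee^{\ii tA}-\rho\|_1\le2|t|/T$.

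\textbf{Reduction to quasimodes.} Choose $\beta=\beta_N$ with $\beta\log N\to0$ and $\beta T\to\infty$. Fix a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and set
\[
\rho'=\int\chi\Big(\frac{A-E}\beta\Big)\rho\,\chi\Big(\frac{A-E}\beta\Big)\frac{\dd E}\beta=\int\ee^{-\ii tA/\beta}\rho\,\ee^{\ii tA/\beta}\,|\widehat\chi(t)|^2\,\frac{\dd t}{2\pi}\,.
\]
The second expression gives $\|\rho'-\rho\|_1\le C/(\beta T)\to0$. In the first, diagonalize $\rho$ and split each vector into its real and imaginary parts. Since $A$ is real, we obtain
\[
N\re\rho'(u,v)=\mathbf E[x(u)x(v)]\,,
\]
where $(E,x)$ is random, $x$ is an $(E,\beta)$-quasimode, and $\mathbf E$ denotes the corresponding expectation. The law of $E$ is the spectral measure of $\psi$ convolved with $\beta^{-1}\chi(\cdot/\beta)^2$. So the probability that $|E|>2\sqrt q-\kappa$ tends to zero when $N\to\infty$ and then $\kappa\to0$.

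Let $x'$ be an independent copy of $x$, and put $r=\langle xx'\rangle$ and $w=\mathbf E[x^2]$. We have $\mathbf E r^2=\frac12\tr\rho'^2+\frac12\tr(\rho'\overline{\rho'})$, and the last trace lies between $0$ and $\tr\rho'^2$. Hence
\begin{equation}\label{e:purity}
\tfrac12\cR_T(\psi)-o(1)\le\mathbf E r^2\le\cR_T(\psi)+o(1)\,,\qquad\|\mu_{\psi,T}-\fu\|_\TV=\tfrac12\langle|w-1|\rangle+o(1)\,.
\end{equation}

Let $\gamma_r$ be the law of two standard Gaussians with correlation $r$, and let $\varphi$ be continuous on $\R^2$ with at most quadratic growth. By Theorem~\ref{thm:quasi}, Proposition~\ref{prp:tail} and a subsequence argument, $\langle\varphi(x,x')\rangle-\gamma_r(\varphi)\to0$ uniformly over pairs with $|E|,|E'|\le2\sqrt q-\kappa$. This difference is bounded for all pairs, so
\begin{equation}\label{e:pair}
\mathbf E\langle\varphi(x,x')\rangle=\mathbf E\gamma_r(\varphi)+o(1)\,.
\end{equation}

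\textbf{Proof of (1).} Let $g$ be a standard Gaussian and $\varphi_L(t)=\min(t^2,L^2)-\E\min(g^2,L^2)$. This function is even and centered, with variance at most $2$. Its Hermite expansion gives $\gamma_r(\varphi_L\otimes\varphi_L)\le2r^2$. By \eqref{e:pair},
\[
\big\langle(\mathbf E\varphi_L(x))^2\big\rangle=\mathbf E\langle\varphi_L(x)\varphi_L(x')\rangle\le2\,\mathbf E r^2+o(1)\,.
\]
Again by \eqref{e:pair}, $\langle|w-1-\mathbf E\varphi_L(x)|\rangle\le2\,\E(g^2-L^2)_++o(1)$. Letting $L\to\infty$ after $N$, we get the upper bound from \eqref{e:purity}.

For the lower bound, test against the function $\mathbf E\min(x'^2,1)$, which has values in $[0,1]$. Under $\gamma_r$, the conditional mean of $t^2-1$ given $t'$ is $r^2(t'^2-1)$. So
\[
\langle|w-1|\rangle\ge\mathbf E\langle(x^2-1)\min(x'^2,1)\rangle=\operatorname{Cov}\big(g^2,\min(g^2,1)\big)\,\mathbf E r^2+o(1)\,.
\]
The covariance is positive, and \eqref{e:purity} concludes.

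\textbf{Proof of (2).} Put $p_\lambda=\|P_\lambda\psi\|^2$ and, if $p_\lambda>0$, $x_\lambda=(N/p_\lambda)^{1/2}P_\lambda\psi$. Then $N\mu_{\psi,\infty}-1=\sum_{\lambda\ne d}p_\lambda(|x_\lambda|^2-1)$. Theorem~\ref{thm:eig} extends to complex eigenvectors by multilinearity, and gives
\[
\big\langle(|x_\lambda|^2-1)(|x_{\lambda'}|^2-1)\big\rangle=\delta_{\lambda\lambda'}\big(1+|\langle x_\lambda^2\rangle|^2\big)+O(N^{-c})\,.
\]
Multiply by $p_\lambda p_{\lambda'}$ and sum, noting that $p_\lambda\langle x_\lambda^2\rangle=\langle\overline\psi,P_\lambda\psi\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
If (1) fails, there are typical graphs with $N\to\infty$, vertices $v=v_N$ and times with $T/\log N\to\infty$ such that $\|\mu_{v,T}-\fu\|_\TV>\varepsilon$. Pass to a subsequence along which the spectral measure $\nu_N$ of $\delta_v$ has a limit $\nu$. Lifting to the tree and using \eqref{e:green}, we have for large $|z|$
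\[
\int\frac{\dd\nu_N(t)}{z-t}=\frac\zeta{1-\zeta^2}\sum_{k\ge0}n_k\zeta^k\,,
\]
where $n_k\le d^k$ counts the non-backtracking walks of length $k$ from $v$ to $v$. By (T2), a ball of fixed radius contains at most one cycle when $N$ is large. So for each $k$, eventually $n_k\le2$. The Stieltjes transform of $\nu$ therefore extends to a bounded holomorphic function off $[-2\sqrt q,2\sqrt q]$, and $\nu$ has a bounded density supported in this interval. Thus $\delta_v$ has its energy in the bulk. Moreover,
\[
\cR_T(\delta_v)\le\iint\min\big(1,4T^{-2}|t-t'|^{-2}\big)\,\dd\nu_N(t)\,\dd\nu_N(t')\to0\,,
\]
where the integrand is $\one_{t=t'}$ if $T=\infty$. This contradicts Theorem~\ref{thm:state}(1).

For (2), let $R=\lfloor\frac12\log_dN\rfloor$. The ball of radius $R$ about $v$ has $O(\sqrt N)$ vertices. For $0\le t\le R/(4d)$, the part of $\ee^{-\ii tA}\delta_v$ outside this ball has norm at most $\sum_{k>R}(dt)^k/k!=o(1)$. So $\mu_{v,T}$ gives the ball a mass of at least $\min(1,R/(4dT))-o(1)$.

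For (3), if $P_\lambda\delta_v\ne0$, then $\|P_\lambda\delta_v\|$ is the value at $v$ of the unit eigenvector $P_\lambda\delta_v/\|P_\lambda\delta_v\|$. By (T3), $\cR_\infty(\delta_v)\le(\log N)^{2C_0}/N$. We conclude by Theorem~\ref{thm:state}(2) and Cauchy--Schwarz.
\end{proof}

\appendix
\section{Discussion}

\subsection{Deterministic graphs}\label{sec:det}
Theorem~\ref{thm:point} does not extend to all expanders of large girth. Suppose a $d$-regular graph contains two copies of a ball of $\mathcal T$, centered at $v$ and $v'$, which share their leaves and are otherwise disjoint. Consider the functions which are radial on the first ball, take the opposite values on the second, and vanish on the leaves and outside the balls. They form an $A$-invariant subspace containing $\delta_v-\delta_{v'}$. So the walk started at $v$ keeps at least half of its mass in the two balls at all times. For $q$ prime, Alon, Ganguly and Srivastava \cite{AGS} construct expanders of logarithmic girth containing such a pair of balls of size $o(N)$.

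\subsection{Further comments}
Apart from the sup norm bound in (T3), which serves only for Theorem~\ref{thm:eig} and its consequences, we used spectral information at the coarse scale $N^{-c}$ alone. In particular, we assumed nothing about eigenvalue spacings or multiplicities.

Two questions remain open here. We have not computed the limit of $\|\mu_{v,T}-\fu\|_\TV$ when $T/\log N$ tends to a positive constant. Also, Theorem~\ref{thm:quasi} excludes the spectral edges. Truncated radial functions have width $O(1/\log^2N)$ at the edges, so the threshold there must be smaller than in the bulk.

\end{document}
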